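# Characterisation of special Lagrangians asymptotic to two non-transverse planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two families of exact special Lagrangians in $\mathbb C^n$ are known to be asymptotic to a pair of planes meeting along a line: products of a Lawlor neck with $\mathbb R$, and Joyce's examples swept out by paraboloids. We prove that there are no other connected ones. No rate of convergence, symmetry, curvature bound or topological restriction is assumed. For planes meeting in higher dimension we obtain the analogous classification, assuming a power rate of convergence.

## 1 Background and Introduction

A union of two planes is the simplest singular special Lagrangian cone. The smooth special Lagrangians asymptotic to it are needed in several places.

1. In gluing constructions, they are the local models which resolve the intersection of two sheets.
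2. In Joyce's programme for Lagrangian mean curvature flow [Jo2], they are models for singularities of density two. An ancient flow with a special Lagrangian blow-down is static [LLS], so this part of the classification of ancient flows is an elliptic problem.
3. In regularity theory, two planes with a common subspace form a basic cylindrical tangent cone, and entire solutions describe how it can be smoothed.

**Remark 1.1.** The neighbouring cases have been studied extensively.

- (*Transverse planes*) Imagi–Joyce–Oliveira dos Santos [IJS] proved that the connected exact examples are the Lawlor necks [La]. Lambert–Lotay–Schulze [LLS] extended this to ancient flows. See [LS, LW, Bl] for related results on almost special Lagrangians and on weak solutions.
- (*Planes of different phases meeting along a line*) Lotay–Schulze–Székelyhidi [LSS] showed that exact almost calibrated ancient flows with this blow-down are translators. Translators with such a two-plane blow-down were recently classified in [Tr].
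- (*Cylindrical cones*) Uniqueness of tangent cones is studied by Collins–Li [CL] and Li [Li], and local examples were constructed by Ye [Ye].

These results leave open the case of non-transverse planes of the same phase, which is our subject. Write $X=(z,x+iy)\in\mathbb C^m\times\mathbb C^k=\mathbb C^n$ with $m\geqslant2$ and $k\geqslant1$, and let
$$\mathbf C=P_+\cup P_-,\qquad P_\pm=\Pi_\pm\times\mathbb R^k,$$
where $\Pi_\pm\subset\mathbb C^m$ are transverse special Lagrangian planes. Any two distinct non-transverse special Lagrangian planes have this form in suitable coordinates. We call $P_+\cap P_-$ the *axis*.

**Theorem 1.2** ([La, Jo1]). *Suppose the characteristic angles of $\Pi_\pm$ add up to $\pi$. Then there is a Lawlor neck $\mathcal N_w\cong S^{m-1}\times\mathbb R$ asymptotic to $\Pi_+\cup\Pi_-$, and a special Lagrangian $\mathcal J_w\cong\mathbb R^{m+1}$ asymptotic to $(\Pi_+\cup\Pi_-)\times\mathbb R$.*

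Joyce's example $\mathcal J_w$ has a neck of width comparable to $|x|^{1/2}$ along one half of the axis. Along the other half its two sheets are disjoint. We show that these examples are the only ones.

**Theorem 1.3.** *Let $L\subset\mathbb C^n$ be a connected, properly immersed, exact special Lagrangian such that:*

- *$tL\to\mathbf C$ as $t\to0$, as varifolds, with multiplicity one on each plane;*
- *if $k\geqslant2$, then $\operatorname{dist}(X,\mathbf C)=O(|X|^{\mu-1})$ at infinity on $L$, for some $\mu<2$.*

*Then, up to a unitary transformation and a translation, $L$ is $\mathcal N_w\times\mathbb R^k$ or $\mathcal J_w\times\mathbb R^{k-1}$ (see Example 2.1).*

**Remark 1.4.** In $\mathbb C^3$ the second condition is empty. Together with the transverse case, the theorem lists all connected exact special Lagrangian $3$-folds asymptotic to two distinct planes. The result is parallel to the classification of global solutions of the obstacle problem by Eberle–Figalli–Weiss [EFW], where paraboloids appear as limits of ellipsoids. Here there is no convexity, and $L$ is not assumed to be a graph.

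### 1.1 Proof Strategy

We follow the scheme by which Li–Mashayekhi–Zhang [LMZ] characterised the $\mathbb Z_2$-harmonic functions of Donaldson and Yan.

- **Analytical preparations.** In [LMZ], the frequency of the differential $du$ transfers information from infinity to the branch set. For us the components of $du$ are coordinate functions on $L$. We use their frequency, and that of the Lagrangian potential, to transfer information from infinity to the axis. This shows that each half-axis carries either two separate sheets or a Lawlor neck. The use of growth rates of coordinate functions also draws on [LSS].

- **Floer-theoretic part.** The Thomas–Yau argument [TY, IJS] removes intersection points of degrees $0$ and $n$. The key idea of [LMZ] is to tolerate such points in a region where the two potentials nearly agree. One then obtains a holomorphic strip of small area through a prescribed point, contradicting monotonicity. We match $L$ with a Joyce model so that the potentials agree at infinity, and confine the unwanted intersections to a distant cut-off region. When $m=2$, Floer theory is also used to exclude necks along both half-axes.

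**Organisation.** Section 2 recalls the models and the Floer-theoretic input. Section 3 classifies the possibly singular cross-sections. Sections 4 and 5 carry out the two steps above. We close with two questions.

## 2 Preliminaries

### 2.1 Potentials and density

Let $\omega,\Omega$ be the standard forms and $\lambda=\omega(X,\cdot)$, so that $d\lambda=2\omega$. Special Lagrangians are calibrated by $\operatorname{Re}\Omega$. A *potential* of $L$ is a function $\beta$ with $d\beta=\lambda|_L$. The potential centred at $X_0$ is $\beta_{X_0}=\beta-\omega(X_0,\cdot)$. It satisfies $\nabla\beta_{X_0}=J(X-X_0)^\perp$. Potentials and linear functions are harmonic on $L$.

Where $L$ is graphical over a Lagrangian plane through $X_0$, it is the graph of $\nabla u$ for a unique $u$ with
$$\beta_{X_0}=X\cdot\nabla u-2u. \tag{2.1}$$
Here $X$ denotes position in the plane, measured from $X_0$.

We use Allard's theorem freely, together with three facts.

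(a) By monotonicity, all area ratios of $L$ are at most $2$, and a point of density $2$ would be the vertex of a cone. A smooth connected cone is a plane. Hence $L$ is embedded, and $\beta$ is not the restriction of an affine function.

(b) By the Michael–Simon inequality, an intrinsic ball of radius $r$ in $L$ has volume at least $cr^n$.

(c) Suppose a special Lagrangian cycle with area ratios at most $2$ contains an open piece of each of two planes, or an open piece of a Lawlor neck. Then it equals their union, or that neck. Indeed its singular set has codimension at least two [Al], so by analytic continuation it contains them entirely. The area bound leaves room for nothing else.

### 2.2 The models

**Example 2.1** ([La, Jo1]; see also [JLT, Theorems A, D, G]). Let $w_1,\dots,w_m$ solve
$$\dot w_j=\prod_{l\ne j}\bar w_l,\qquad (w_1\cdots w_m)(0)=-i\gamma,\quad\gamma>0,$$
on the maximal interval $(-T,T)$. Then $\operatorname{Im}(\bar w_j\dot w_j)=\gamma$, and the $|w_j|^2$ differ by constants. Each $\arg w_j$ increases by a total amount $\phi_j$. We have $\sum\phi_j=\pi$, and all such angles occur. For $m=2$, $T=\infty$. For $m\geqslant3$, $T$ is finite, and as $s\to\pm T$,
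$$|w_j|\asymp(T-|s|)^{-1/(m-2)},\qquad|\arg w_j(s)-\arg w_j(\pm T)|\leqslant C|w_j|^{-m}. \tag{2.2}$$
Writing $\xi w=(\xi_1w_1,\dots,\xi_mw_m)$, set
$$\mathcal N_w=\{\xi w(s):\xi\in S^{m-1}\},\qquad
\mathcal J_w=\Big\{\Big(\xi w(s),\tfrac12\big(|w_1(s)|^2-|\xi|^2\big)+i\gamma s\Big):\xi\in\mathbb R^m\Big\}.$$
Both families are closed under dilation. The potential of $\mathcal N_w$ is $\gamma s$. The formula shows that $\mathcal J_w$ satisfies the hypotheses of Theorem 1.3 with $k=1$. For large $R$, its slice at $x=-R$ is close to $\sqrt{2R}\,\mathcal N_w$ at scale $\sqrt R$.

**Remark 2.2.** For $m=2$, write the planes as $\operatorname{diag}(e^{\pm i\phi_1/2},e^{\pm i\phi_2/2})\mathbb R^2$ in unitary coordinates. Since the angles $\pi-\phi_j$ also add up to $\pi$, there are two necks up to dilation. One meets $\mathbb R^2$ cleanly along an ellipse and misses $i\mathbb R^2$. For the other, these roles are exchanged.

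### 2.3 Floer-theoretic input

We use $\mathbb Z_2$ coefficients. Transverse intersection points of special Lagrangians with the same grading have degrees between $1$ and $n-1$ [IJS, §2.2].

**Theorem 2.3** ([Ab]; see also [FSS]). *A closed, connected, embedded, exact, graded Lagrangian in $T^*S^n$ is isomorphic to a shift of the zero section in the derived Fukaya category.*

**Proposition 2.4** ([IJS, Theorem 2.15], in the form used in [LMZ]). *Let $L_0,L_1$ be transverse, closed, embedded, exact, graded Lagrangians in a symplectic Calabi–Yau Liouville manifold of dimension $2n$, isomorphic in the derived Fukaya category. Fix a compatible almost complex structure which is convex at infinity. Then through any point of $L_0$ there passes a possibly broken holomorphic strip, with boundary on $L_0\cup L_1$ and with corners of degrees $0$ and $n$.*

By Stokes' theorem, the area of this strip is bounded by a fixed multiple of the largest difference between the two potentials at its corners.

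## 3 Uniqueness of cross-sections

The cross-sections of $L$ arise as weak limits, so we cannot assume they are smooth. For smooth cross-sections the next statement is contained in [IJS]. We prove the version we need directly; compare also [LW, Bl].

**Proposition 3.1.** *Let $S$ be a special Lagrangian integral cycle in $\mathbb C^m$. Suppose that outside a compact set it consists of multiplicity one graphs of $\nabla u_\pm=O(|z|^{-1/2})$ over $\Pi_\pm$. Suppose its regular part has a potential $\beta$ which is bounded on bounded sets. Then $S$ is $\Pi_+\cup\Pi_-$ or a Lawlor neck. Up to dilation, at most one neck occurs if $m\geqslant3$, and two occur if $m=2$.*

**Lemma 3.2.** *Let $h$ be a harmonic function with values in $(-T,T)$ on a smooth special Lagrangian in $\mathbb C^m$. Put $Y_j=\operatorname{Im}(\overline{w_j(h)}z_j)$. Then $\sum Y_j^2$ is subharmonic.*

*Proof.* At a given point, set $a_j=|w_j|^{-2}$, $a_j'=\sum_{l\ne j}a_l$ and $p=|w_1\cdots w_m|$. The ODE gives $\ddot w_j=p^2a_ja_j'w_j$.

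Choose an oriented orthonormal frame with $\nabla h=|\nabla h|e_m$. In the matrix of this frame, multiply row $j$ by $\bar w_j/|w_j|$ and the last column by $w_1\cdots w_m/p$. This gives $U\in SU(m)$; let $B=\operatorname{Im}U$. Then $e_\alpha Y_j=a_j^{-1/2}B_{j\alpha}$ for $\alpha<m$. With $t_j=|\nabla h|\,p\,a_j^{1/2}Y_j$, we also have
$$Y_j\Delta Y_j=a_j't_j^2+2t_jB_{jm}\geqslant-B_{jm}^2/a_j'.$$
It therefore suffices to prove that for every unit vector $\nu$,
$$\sum_j\frac{(B\nu)_j^2}{a_j'}\leqslant\sum_j\frac{|B_j|^2-(B\nu)_j^2}{a_j}, \tag{3.1}$$
where $B_j$ is the $j$-th row of $B$.

First we prove (3.1) for a symmetric trace-free matrix $B$. For $\eta\in\mathbb R^m$ let $M=\nu\eta^T-(\eta\cdot\nu)I$. Then $\langle B,M\rangle=\eta\cdot B\nu$, $M\nu=0$, and $|M_j|^2\leqslant|\eta|^2-\eta_j^2$. By Cauchy–Schwarz, $(\eta\cdot B\nu)^2$ is at most $\sum a_j'\eta_j^2$ times the right side of (3.1). Now take $\eta_j=(B\nu)_j/a_j'$.

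After normalising $\sum a_j=1$, the validity of (3.1) for all $\nu$ is equivalent to
$$BB^T\leqslant\Big(\sum_j|B_j|^2/a_j\Big)\operatorname{diag}(a_ja_j'),$$
which is linear in $BB^T$. For $B=\operatorname{Im}U$ we have $BB^T=\frac12(I-\operatorname{Re}UU^T)$. Its eigenvalues are $\sin^2\alpha_j$ with $\sum\alpha_j\in\pi\mathbb Z$. Each $|\sin\alpha_j|$ is at most the sum of the others, so there are complex numbers with these moduli and sum zero. Taking their real and imaginary parts as eigenvalues, we write $BB^T$ as a sum of squares of two symmetric trace-free matrices. This proves (3.1). ∎

*Proof of Proposition 3.1.* For $m=2$, hyperkähler rotation turns $S$ into a conic $\zeta_1\zeta_2=c$. The period of $\lambda$ is a non-zero real-linear function of $c$. Exactness leaves $c=0$ and two rays, which are the necks of Remark 2.2.

Let $m\geqslant3$. Iterating $\Delta u_\pm=O(|D^2u_\pm|^3)$ gives
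$$u_\pm=c_\pm+f_\pm r^{2-m}+O(r^{1-m}),$$
with the corresponding derivative bounds. The singular set is $\mathcal H^{m-1}$-null. Hence integration by parts and the maximum principle apply to functions on the regular part which are bounded on bounded sets together with their gradients.

If $\nabla\beta=0$, then $S$ is a cone and equals $\Pi_+\cup\Pi_-$. Otherwise $c_+\ne c_-$ and $f_-\ne0$, because $\int_S|\nabla\beta|^2$ is a constant multiple of $(c_+-c_-)f_-$. Write $\Pi_-=\mathbb R^m$ and $\Pi_+=\operatorname{diag}(e^{i\phi_j})\mathbb R^m$, with $0<\phi_j<\pi$ and $\sum\phi_j=\kappa\pi$.

*Case $\kappa=1$.* The case $\kappa=m-1$ follows by exchanging the planes. Fix $w$ with limiting planes $\Pi_\pm$. Let $h$ be the affine function of $\beta$ with limits $\pm T$ at the two ends. Then $|h|\leqslant T$.

Apply Lemma 3.2 to $h_R=(1-R^{2-m})h$. On $\partial B_R$ we have $T-|h_R|\asymp R^{2-m}$, so (2.2) gives $Y_j=O(R^{2-m})$ there. By the maximum principle the same bound holds in $B_R$. Let $R\to\infty$. Wherever $\nabla\beta\ne0$ we have $|h|<T$, and we obtain $z=\xi w(h)$ with $\xi$ real.

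Now $d\beta=\lambda=\gamma|\xi|^2dh$, so $|\xi|$ is constant. By fact (c), $S$ is a dilate of $\mathcal N_w$.

*Case $2\leqslant\kappa\leqslant m-2$.* We first find unit imaginary quaternions $q_j$, not all equal, with $\prod e^{q_j\phi_j}=(-1)^\kappa$. Let $\sigma_j=\phi_1+\dots+\phi_j$. If $\sigma_j\in\pi\mathbb Z$ for some $j<m$, use different quaternions on the two blocks.

Otherwise, among the intervals $(\sigma_{j-1},\sigma_j)$ with $2\leqslant j\leqslant m-1$, exactly $\kappa-1\geqslant1$ contain a multiple of $\pi$, and $m-1-\kappa\geqslant1$ do not. We have
$$\operatorname{Re}(e^{q\sigma}e^{q'\phi})=\cos(\sigma+\phi)+(1-\langle q,q'\rangle)\sin\sigma\sin\phi.$$
So a small tilt of $q'$ increases the angle of the partial product at a step of the first kind, and decreases it at a step of the second kind. Tilt once at each kind of step, by amounts which cancel.

By Nance's theorem [Na], $\varphi=\operatorname{Re}\bigwedge_j(dx_j+q_jdy_j)$ is a calibration. It calibrates both planes. Thus $\psi=\operatorname{Re}\Omega-\varphi$ is non-negative on $S$, and it vanishes on $m$-vectors with at least $m-1$ factors in $\Pi_+$ or in $\Pi_-$. Hence
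$$\int_{S\cap B_R}\psi=\frac1m\int_{S\cap\partial B_R}\iota_X\psi=O(R^{-m}),$$
and $\psi|_S=0$. On the end over $\Pi_-$, with $u=u_-$,
$$\psi=\tfrac12\Big|\sum_ju_{jj}q_j\Big|^2+\sum_{j<l}(1-\langle q_j,q_l\rangle)u_{jl}^2+O(|D^2u|^3).$$
This forces $f_-=0$, a contradiction. ∎

## 4 Analytical Preparations

We pass to subsequences without comment. An assertion "for large $R$" is proved by arguing along an arbitrary sequence $R\to\infty$.

### 4.1 The frequency function

Besides harmonic functions on $L$, we consider solutions of
$$\operatorname{div}(A\nabla v)=0, \tag{4.1}$$
with $A$ uniformly close to the identity. A *pair* means two functions $v_\pm$ on $P_\pm$. They need not agree on the axis.

**Lemma 4.1.** *Let rescaled translates $L_i$ of $L$ converge to $\mathbf C$. Let $v_i$ solve (4.1) in an open set, with $A_i\to I$ uniformly and $v_i$ locally bounded in $L^2$. Then the $v_i$ are locally uniformly bounded, and they converge away from the axis to a harmonic pair. Local $L^2$ norms converge. If the limit is zero, the convergence is locally uniform.*

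*Proof.* The Michael–Simon inequality and Moser iteration bound the supremum by the $L^2$ norm. Away from the axis the $L_i$ converge smoothly, so elliptic estimates give a harmonic limit. It is bounded, and the axis has codimension $m\geqslant2$, so it extends across the axis. The last two assertions follow from the supremum bound. ∎

For a centre $X_0$, define
$$[v]_\rho^2=\inf_{c\in\mathbb R}\rho^{-n}\int_{L\cap B_\rho(X_0)}(v-c)^2,\qquad I_v(\rho)=\log_2\frac{[v]_{2\rho}}{[v]_\rho}.$$
Fix a metric for weak convergence of measures. We call $L$ *$\varepsilon$-conical at scale $\rho$* if $(L-X_0)/\rho$ is within $\varepsilon$ of $\mathbf C$. For small $\varepsilon$, the part of $L\cap B_\rho(X_0)$ with $|z-z(X_0)|\geqslant\rho/2$ then consists of two graphs. The *jump* of $v$ at scale $\rho$ is its mean on the $+$ graph minus its mean on the $-$ graph.

**Lemma 4.2.** *There is $d_0\in(0,\frac1{10})$ with the following property. For every non-integer $d>0$ there is $\varepsilon>0$ such that, if $L$ is $\varepsilon$-conical at scale $\rho$, and $v$ is a non-constant solution of (4.1) in $B_{4\rho}(X_0)$ with $|A-I|\leqslant\varepsilon$, then:*

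1. *$I_v(2\rho)\leqslant d$ implies $I_v(\rho)\leqslant d$.*
2. *If $I_v(\rho)\leqslant d_0$, the jump of $v$ at scale $\rho$ is non-zero. Two such functions are not orthogonal for $[\cdot]_\rho$.*

*Proof.* By Lemma 4.1 we may pass to a limiting harmonic pair. For such a pair, $[v]_\rho^2=\sum_{j\geqslant0}c_j\rho^{2j}$ with $c_j\geqslant0$, where $c_0$ comes from the component along the constant pair $(1,-1)$.

Hence the frequency is strictly increasing, unless it is a constant integer. This gives (1). If $I_v\leqslant d_0$, then $c_0$ accounts for all but a fraction $O(d_0)$ of $[v]_\rho^2$. This gives (2). ∎

**Corollary 4.3.** *Take $X_0=0$, and let $v$ be a non-constant harmonic function of polynomial growth on $L$.*

1. *As $R\to\infty$, $I_v(R)$ tends to an integer $\deg v$. Modulo constants, the normalised blow-downs of $v$ are non-zero homogeneous pairs of this degree. In particular, the degree is determined by the growth away from the axis.*
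2. *If $\deg v<d$, then $I_v(R)\leqslant d$ for $R\geqslant R(d)$, independently of $v$.*
3. *Any two functions of degree $0$ are linearly dependent modulo constants.*
4. *Suppose all non-zero elements of a finite-dimensional space have degree $1$. Then the normalised blow-downs of any sequence of its elements are linear pairs, modulo constants.*

*Proof.* By Lemma 4.2(1), the inequality $I_v>d$ at one large scale persists at all its dyadic multiples. This gives (1) and (2). Item (3) follows from Lemma 4.2(2). For (4), compactness of the unit sphere gives $\frac12<I_v\leqslant\frac32$ at all large scales, uniformly in $v$. ∎

### 4.2 Descent to the axis

In this subsection $k=1$ and $e=\partial_x$. Along a sequence $R\to\infty$, suppose we are given:

- centres $X_0$, with $X_0/R$ converging to a point of the axis;
- vectors $e'\to e$;
- numbers $b$ with $c\leqslant|b|=o(R)$.

Put $y'=\omega(e',\cdot)$ and $\beta_0=\beta_{X_0}$. Assume that at scale $R$, modulo constants, $y'/b$ and $\beta_0/(bR)$ are locally bounded and converge to harmonic pairs. Assume that the differences $v_+-v_-$ of these two pairs at $\lim X_0/R$ are non-zero. Call them $j_y$ and $j_\beta$.

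**Proposition 4.4.** *There are $\theta>0$ and scales $\rho_0$, with $|b|\ll\rho_0\leqslant C\sqrt{|b|R}$, such that:*

1. *$L$ is $\varepsilon$-conical about $X_0$ at all scales in $[\rho_0,\theta R]$, where $\varepsilon$ is small enough for Lemma 4.2 with $d=d_0/2$ and $d=d_0$.*
2. *$(L-X_0)/\rho_0$ converges smoothly to $S\times\mathbb R$, where $S$ is a Lawlor neck or the immersed union $\Pi_+\cup\Pi_-$. At every scale $\geqslant1$, the jump of its potential has the sign of $bj_\beta$.*
3. *For some $t=-R(j_\beta/j_y+o(1))$, we have $|\nabla(\beta_0+ty')|=o(\rho_0)$ on $B_{\Lambda\rho_0}(X_0)$, for every fixed $\Lambda$.*

*Proof.* Since $j_y,j_\beta\ne0$, for small $\theta$ both $y'$ and $\beta_0$ have frequency at most $d_0/2$ on $[\theta R,2\theta R]$. Let $\rho_0$ be the largest $\rho\leqslant\theta R$ at which either the distance from $\mathbf C$ equals $\varepsilon$, or $[\beta_0]_\rho=\rho^2$.

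By Lemma 4.2, both frequencies stay at most $d_0/2$ down to $\rho_0$. Their jumps do not vanish, so they keep their signs. In particular,
$$c(\rho/R)^{d_0/2}|b|R\leqslant[\beta_0]_\rho\leqslant C|b|R\qquad(\rho_0\leqslant\rho\leqslant\theta R). \tag{4.2}$$
As $[\beta_0]_\rho\leqslant\rho^2$ in this range, $\rho_0\gg|b|$.

Use $X_0$ as origin, and write the sheets in the cone $|z|\geqslant|X|/2$ as graphs of $\nabla u_\pm$. By (2.1), $\frac d{ds}\big(\nabla u_\pm(sX)/s\big)=\nabla\beta_0(sX)/s^2$. Integrating and using the frequency bound, we find that at distance $\rho\in[\rho_0,\theta R]$,
$$|\nabla u_\pm|\leqslant C\frac{[\beta_0]_\rho}{\rho}+C\frac\rho R\sup_{|X|=\theta R}|\nabla u_\pm|. \tag{4.3}$$
The last term is $o(\rho)$.

Let $L_\infty$ be the limit of the currents $(L-X_0)/\rho_0$. If $[\beta_0]_{\rho_0}=o(\rho_0^2)$, then (4.3) and fact (c) give $L_\infty=\mathbf C$. This contradicts the choice of $\rho_0$. Hence $[\beta_0]_{\rho_0}\asymp\rho_0^2$, and $\rho_0^2\leqslant C|b|R$.

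The oscillation of $y'$ is $O(|b|)=o(\rho_0)$. So $y$ is constant on $L_\infty$, and the Lagrangian condition gives $L_\infty=S\times\mathbb R$. By (4.3), $S$ has two graphical ends with $|\nabla u_\pm|\leqslant Cr^{d_0-1}$. If $S$ has a point of density $2$, it is a cone and equals $\Pi_+\cup\Pi_-$. Otherwise the convergence is smooth near regular points, and $\beta_0/\rho_0^2$ converges modulo constants to a locally bounded potential. Proposition 3.1 now applies.

If $S$ is a neck, smooth convergence follows from Allard's theorem. If $S=\Pi_+\cup\Pi_-$, we separate the sheets by the potential, in the spirit of Neves [Ne]. The limit potential takes two distinct constant values. By fact (b), every point is at small rescaled intrinsic distance from the region of smooth convergence. Since $|\nabla\beta_0|\leqslant|X-X_0|$, the rescaled potential is everywhere close to one of the two values. Thus $L$ splits locally into two pieces, and Allard's theorem applies to each. This proves (1) and (2).

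For (3), choose $t$ so that $g=\beta_0+ty'$ is orthogonal to $y'$ at scale $\rho_0$. By Lemma 4.2, $I_g>d_0$ at all dyadic multiples of $\rho_0$ up to $\theta R$. Consider the limit of $g/(|b|(R+|t|))$ at scale $R$. Its two values at $\lim X_0/R$ must agree, since otherwise its frequency at small scales would be below $d_0$. This gives the formula for $t$. By (4.2),
$$[g]_{2\Lambda\rho_0}\leqslant C_\Lambda(\rho_0/R)^{d_0}|b|R=o(\rho_0^2),$$
and elliptic estimates finish the proof. ∎

**Remark 4.5.** Call $S$, up to dilation, the *type* of the centre. There are finitely many types. We have $[\beta_0]_\rho\ll\rho^2$ for $\rho\gg\rho_0$, so two sequences of centres at bounded distance have comparable scales and the same type. Hence the type is eventually constant along a continuous family of centres to which the proposition applies.

### 4.3 Growth of the potential

**Proposition 4.6.** *We have $\deg\beta\leqslant1$.*

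*Proof.* Outside any conical neighbourhood of the axis, integration along rays gives $\beta=O(|X|^2)$. By fact (b), every point $X\in L$ is joined to such a region by a path of length $O(|X|)$. So the bound holds everywhere, and $\deg\beta\leqslant2$.

If $k\geqslant2$, we may assume $\mu>0$. The rate hypothesis then gives $\beta=O(|X|^\mu)$ away from the axis, and we are done.

Let $k=1$, and suppose $\deg\beta=2$. Put $\eta=[\beta]_R/R^2$. At scale $R$, $D^2\beta/\eta$ converges on the sheets to constant symmetric forms $B_\pm$, not both zero. Subtract from $y$ its orthogonal projection, for $[\cdot]_R$, onto the linear functions of $(z,x)$. After normalisation this gives $y_R=\omega(e_R,\cdot)$, with unit vectors $e_R\to e$.

**Step 1: $[\beta]_R=o(R[y_R]_R)$.** Suppose not, and rescale so that $R=1$. By Corollary 4.3(2), normalised limits of $y_R$ are affine pairs. Hence, away from the axis,
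$$X\cdot\nabla D^2u_\pm=D^2\beta=\eta(B_\pm+o(1)),\qquad\partial_{e_R^\pm}D^2u_\pm=D^2y_R=o(\eta),$$
where $e_R^\pm$ is the projection of $e_R$ to $P_\pm$.

Subtract from $D^2u_\pm$ its value at a base point. Divide by the sum of $\eta$ and the oscillation of $D^2u_\pm$ on a fixed neighbourhood of $\{|z|=1,\ x=0\}$. The two equations bound the quotient locally off the axis. The linearised special Lagrangian equation then gives a harmonic limit, of the form
$$G=sB_\pm\log|z|+G_0(z/|z|),\qquad s+\operatorname{osc}G=1.$$
Harmonicity forces $G_0$ to be constant and $(m-2)sB_\pm=0$. Since $G$ is a limit of Hessians, $\nabla G$ is symmetric, and this gives $sB_\pm=0$ also for $m=2$. So $G$ is constant, $s=1$, and $B_\pm=0$, a contradiction.

**Step 2: structure near the axis.** By Step 1, $[y_R]_R\geqslant R^{1-o(1)}$. So all non-zero linear functions have degree $1$. By Corollary 4.3(4) and orthogonality, at scale $R$ we have, modulo constants,
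$$y_R=\pm\epsilon x+o(|\epsilon|R)$$
on the two sheets. Here $\epsilon=\epsilon_R\to0$ and $\eta=o(|\epsilon|)$.

Proposition 4.4 applies at $X_0=x_0e_R$ for $|x_0|\asymp R$, with $b=\epsilon R$ and $\beta_0=\beta-x_0y_R$. The jump of $\beta_0$ has the sign of $-\epsilon$, and $t=x_0(1+o(1))$. By Remark 4.5, each half-axis has a fixed type.

Cut each neck along the hypersurface $\Gamma$ where the $\mathbb C^m$-component, measured from the line $\mathbb Re_R$, is equidistant from $\Pi_\pm$. At scale $\rho_0$, $\Gamma$ converges smoothly to $\{s=0\}\times\mathbb R$. This divides $L$, in a fixed rescaled annulus, into two parts $L^\pm$.

**Step 3: a balancing formula.** Let $H$ be Hermitian, let $\zeta=JHX$, and let $\chi=\chi(|X|/R)\geqslant0$ be supported in the annulus. Then $\operatorname{div}_L\zeta=0$ and $\zeta\cdot X=0$, so
$$\operatorname{div}(\chi\zeta^T)=|X|^{-1}(\partial_r\chi)\,\nabla\beta\cdot HX.$$
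Integrate over $L^+$. By Caccioppoli's inequality, $\nabla\beta/(\eta R)$ is bounded in the rescaled $L^2$ norm. So a thin neighbourhood of the axis contributes little, and we obtain
$$-c_\chi\,\eta R^n\big(\operatorname{tr}(B_+H|_{P_+})+o(1)\big)=\int_\Gamma\chi\,\zeta\cdot\nu,\qquad c_\chi>0. \tag{4.4}$$
Here $\nu$ is the outward conormal. The same formula holds on $L^-$.

The right side of (4.4) equals $\int_\Gamma\chi\,\iota_\zeta\operatorname{Re}\Omega$. Fill $\Gamma$ by segments to the line $\mathbb Re_R$ and apply Stokes' theorem. This bounds the integral by $C|H|\int\rho_0^m\,dx_0$, taken over the necks near the support of $\chi$. As $(B_+,B_-)\ne0$, we get
$$\eta R^n\leqslant C\int\rho_0^m\,dx_0. \tag{4.5}$$

Now take a larger cut-off, equal to $1$ near the support of the first, and let $H$ be the projection onto $\mathbb Ce_R$. By Proposition 4.4(3),
$$\zeta\cdot\nu=x_0\partial_\nu y_R+o(\rho_0)=-\partial_\nu\beta_0+o(\rho_0).$$
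The potential of a Lawlor neck has non-zero derivative across $\{s=0\}$. So on $\partial L^+$ this quantity has size comparable to $\rho_0$ and the sign of $-\epsilon$. Comparing (4.4) with (4.5) yields
$$\operatorname{sign}(\epsilon)\,(B_+-B_-)(e,e)>0. \tag{4.6}$$

**Step 4: contradiction.** Choose a cotangent chart whose base contains the axis and whose fibre is transverse to both planes. Away from the axis the sheets are graphs of $\nabla U_\pm$, and (2.1) still holds.

Evaluate $D^2(U_+-U_-)$ at distance $R$ along a fixed ray off the axis. Its limit has kernel $\mathbb Re$. Let $\sigma(R)\to0$ be the corresponding simple eigenvalue. Applying this matrix to the base component of $e_R$ gives the difference of the gradients of $y_R$ on the two sheets. Hence $\sigma=2\epsilon(1+o(1))$.

By (2.1), $R\sigma'=\eta\big((B_+-B_-)(e,e)+o(1)\big)$. So (4.6) shows that $\sigma\sigma'>0$ for all large $R$. This contradicts $\sigma\to0$. ∎

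### 4.4 The end of $L$

Away from the axis $u_\pm=o(|X|^2)$, so (2.1) integrates to
$$u_\pm(X)=-\int_1^\infty\beta(sX)s^{-3}\,ds. \tag{4.7}$$
By Proposition 4.6, $\nabla u_\pm=O(|X|^{1/2})$. Hence every linear combination of $y_1,\dots,y_k$ is constant or has degree $0$.

If such a combination $\omega(e',\cdot)$ is constant, then $e'$ is tangent to $L$, and $L$ splits off a line. By Corollary 4.3(3) we can repeat this until $k\leqslant1$. If we reach $k=0$, the exterior expansion shows that each $\nabla u_\pm$ is a constant plus $O(|X|^{-1})$. After a translation, Proposition 3.1 then gives a Lawlor neck.

**From now on, $k=1$ and $y$ is non-constant.** We must show that $L$ is a Joyce example.

**Proposition 4.7.** *For large $R$ there are $X_R\in\{x=0\}$ and $b=b_R$, with $|X_R|\leqslant R^{o(1)}$ and $c\leqslant|b|\leqslant R^{o(1)}$, with the following property. Take $X_R$ as origin, and normalise the potential to have mean zero on $L\cap B_R$. Then for fixed $K$ we have $|y|\leqslant C|b|$ and $|\beta|\leqslant C|b|R$ on $B_{KR}$. Away from the axis, smoothly at scale $R$,*
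$$\beta=\mp bx+o(|b|R),\qquad u_\pm=\pm bx+o(|b|R),\qquad y=\pm b+o(|b|). \tag{4.8}$$

*Proof.* Consider the span of $\beta$ and the linear functions of $(z,x)$. By fact (a) and Corollary 4.3(3), all its non-zero elements have degree $1$.

Choose $X_R\in\{x=0\}$ to minimise $[\beta_{X_R}]_R$. Then $R|X_R|\leqslant C[\beta]_R=R^{1+o(1)}$. The normalised limit of $\beta_{X_R}$ is a linear pair orthogonal to the functions of $(z,x)$, so it is a multiple of $(x,-x)$. This defines $b$, with $|b|R$ a fixed multiple of $[\beta_{X_R}]_R$, and gives the first formula.

The second formula follows from (4.7), since Corollary 4.3(2) controls the tail of the integral. The third follows from $y=\partial_xu_\pm$. Hence $|b|\asymp[y]_R$, which gives the remaining bounds. ∎

Comparing (4.8) at scales $R$ and $2R$ shows that $b_R$ and $X_R$ change by $o(|b|)$, and the normalisation of the potential changes by $o(|b|R)$.

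Proposition 4.4 applies at $X_0=X_R+x_0e$ for $R/K\leqslant|x_0|\leqslant KR$. Here $\beta_0=\beta-x_0y$. Its jump has the sign of $-bx_0$, and $t=2x_0(1+o(1))$. So each half-axis is either *planar* or carries a neck of fixed type. At distance $\rho\geqslant\rho_0$ from the axis, (4.2) and (4.3) give
$$|\nabla u_\pm|\leqslant C\rho^{-1}\min\{|b|R,\ \rho_0^2(\rho/\rho_0)^{d_0}\}+C|b|\rho/R. \tag{4.9}$$

**Proposition 4.8.**

1. *Along a planar half-axis both graphs extend across the axis, and (4.8) holds there.*
2. *Along a neck, let $r(x_0)$ be the minimum of $|z|$ on the slice $x=x_0$. Then $r(x_0)^2/|x_0|$ is constant up to a factor $1+o(1)$ for $R/K\leqslant|x_0|\leqslant KR$.*
3. *At least one half-axis carries a neck.*

*Proof.* (1) By Proposition 4.4(2) and (4.9), each sheet is a graph with slope $o(1)$. By (2.1) and (4.9), $|u_\pm|\leqslant C|b|R$. Interior estimates now extend (4.8) across the axis.

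(2) Proposition 4.4(3) says that the normal component of $X-X_0+te$ is $o(\rho_0)$. Following its tangential component on the neck gives $d\log|z|/d\log|x|=\frac12+o(1)$. So the same holds for the minimum $r$, and we integrate.

(3) Otherwise $L$ has two graphical ends, on which $u_\pm$ is affine up to $O(|X|^{2-n})$. Then $y=\partial_xu_\pm$ is bounded and $\nabla y=O(|X|^{-n})$. Integration by parts gives $\int_L|\nabla y|^2=0$, a contradiction. ∎

## 5 Floer-theoretic Part

### 5.1 Excluding a second neck

**Proposition 5.1.** *Exactly one half-axis carries a neck.*

*Proof.* Suppose both do. The jumps of their potentials have opposite signs, so their types differ. By Proposition 3.1, $m=2$.

By Remark 2.2 there is a Lagrangian plane $\Pi$, transverse to $\Pi_\pm$, which meets the neck type at $x>0$ cleanly along an ellipse and misses the other type. Fix a large $R$, use $X_R$ as origin, and put $F_t=\Pi\times(t+i\mathbb R)$. Proposition 4.4 and (4.9) give $L\cap F_{-R}=\emptyset$.

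At scale $\rho_0$ near $Re$, $L$ is a small exact graph over the product of the neck with $\mathbb R$. After a compactly supported Hamiltonian isotopy it agrees with this product near the ellipse. Then $L\cap F_R$ is a single clean circle.

By Section 4, $L$ has bounded curvature and a tubular neighbourhood of uniform width. Moreover, $L$ and $F_t$ diverge from each other at infinity, uniformly for $|t|\leqslant R$. So Floer cohomology is defined for these exact Lagrangians, and it is invariant under compactly supported Hamiltonian isotopies. The required compactness follows from the monotonicity lemma [Si].

By Poźniak's theorem on connected clean intersections [Po],
$$HF(L,F_R)\cong H^*(S^1;\mathbb Z_2)\ne0.$$
On the other hand, the translation taking $F_R$ to $F_{-R}$, cut off outside a large ball, displaces $F_R$ from $L$. This is a contradiction. ∎

### 5.2 Models as graphs over $L$

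After changing the sign of the last coordinate, we may assume the neck lies along $x<0$ and has type $\mathcal N_w$. A *model* is a translated dilate of $\mathcal J_w$, together with a potential $\beta'$. All results of Section 4 apply to $\mathcal J_w$.

Let $\varrho$ be the distance to the negative half-axis. Outside a compact set, each sheet of $L$ has bounded geometry at scale $\varrho$. Moser's construction gives a Weinstein map $\Phi$ on $\{|\alpha|<c\varrho\}\subset T^*L$. It is a symplectic immersion with uniform scale-invariant estimates. It is injective on $\{|\alpha|<c\}$, because the sheets along the positive half-axis are at distance comparable to $|b|\geqslant c$.

Write $\Phi^*\lambda=d\Psi-2\alpha$, where $\alpha$ is the tautological form and $\Psi=\beta$ on $L$. A model which is graphical over part of $L$ is the graph of $dV$, where $2V=\Psi-\beta'$. If $q$ is the point of the model over $p$, integration along the fibre gives
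$$2V(p)=\beta(p)-\beta'(q)+\omega(p,q)+O(|p-q|^2). \tag{5.1}$$
This formula does not depend on the choice of origin.

The closed form $\operatorname{Im}\Omega$ vanishes on both Lagrangians. Cartan's formula along the graphs of $s\,dV$, $0\leqslant s\leqslant1$, shows that $V$ solves (4.1) with
$$|A-I|\leqslant C\big(|\nabla V|/\varrho+|\nabla^2V|\big). \tag{5.2}$$

For large $R$ we define a reference model $\mathcal J_R$. Dilate $\mathcal J_w$ so that its neck at $x=-R$ has width asymptotic to $r(-R)$. The dilation factor is $O(|b|)$, so Proposition 4.7 applies to this dilate at scale $R$, with some slope $b'$. Translate it so that its centre is $X_R$, and normalise its potential as in that proposition.

**Lemma 5.2.** *On every annulus $R/K\leqslant|X|\leqslant KR$, the model $\mathcal J_R$ is a graph over $L$ with $A\to I$. Moreover, $b'/b\to1$ and $\sup|V|=o(|b|R)$.*

*Proof.* By Proposition 4.8(2), the two Lagrangians have the same limit at each neck scale. At distance at least $\Lambda\rho_0$ from the neck, (4.9) shows that both are graphs over $P_\pm$ with slopes which are small for large $\Lambda$. Near the positive half-axis we use Proposition 4.8(1). This proves the first assertion.

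Put $\bar b=|b|+|b'|$. Apply (5.1) with origin at the nearest point of the axis. Together with (4.9), this gives $|V|\leqslant C\bar bR$.

Now dilate $\mathcal J_R$ by $e^\tau$, with $\tau$ small and fixed. The model remains graphical, and $|A-I|\leqslant C|\tau|+o(1)$. Away from the axis, (4.8) and (5.1) give
$$V=\pm(e^\tau b'-b)x+o(\bar bR). \tag{5.3}$$

At $x_0=-R$ the neck has been dilated by $e^{\tau/2}$. So at scale $\rho_0$, modulo constants, $V=-\frac\tau2\beta_0+(O(\tau^2)+o(1))\rho_0^2$. For $\tau\ne0$, its jump there has the sign of $\tau bx_0$.

Unless $e^\tau b'-b=o(\bar b)$, (5.3) shows that $V$ has frequency at most $d_0$ at a small fixed multiple of $R$. By Lemma 4.2, its jump then keeps the same sign down to $\rho_0$. Thus $\tau b(e^\tau b'-b)>0$. Using both signs of $\tau$ and letting $\tau\to0$, we get $b'/b\to1$.

The last assertion follows from (5.3) with $\tau=0$ and Lemma 4.1. ∎

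### 5.3 Data matching

With $X_R$ as origin, parametrise the models near $\mathcal J_R$ by $a=(\tau,Z,c)$. The model is $e^\tau\mathcal J_R+Z$, with potential $e^{2\tau}\beta'+\omega(Z,\cdot)+2c$. Here $\beta'$ is transported from $\mathcal J_R$. Set
$$|a|_R=|\tau||b|R+|Z_x||b|+(|Z_z|+|Z_y|)R+|c|.$$
Fix a small $\delta>0$. The models with $|a|_R\leqslant\delta|b|R$ are graphs of $dV_a$ over $R/4\leqslant|X|\leqslant16R$. Those with $|a|_R=o(|b|R)$ satisfy the conclusions of Lemma 5.2 on every fixed annulus. By the remark after Proposition 4.7 and by Proposition 4.8(2), $\mathcal J_{2R}$ is of this kind.

Differentiate the definition of $V_a$, using that $d\Psi=\lambda$ along the fibres. We obtain
$$-\dot V_a(p)=f(q),\qquad f=\dot\tau e^{2\tau}\beta'+\omega(\dot Z,X-\tfrac12Z)+\dot c. \tag{5.4}$$
By Proposition 4.7, $|f|\leqslant C_K|\dot a|_R$ on the whole part of the model in $B_{KR}$. Away from the axis, $f$ agrees with
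$$\pm b(\dot Z_x-\dot\tau x)+\omega(\dot Z_z,z)-\dot Z_yx+\dot c, \tag{5.5}$$
up to an error $\big(C|a|_R/(|b|R)+o(1)\big)|\dot a|_R$.

The expressions (5.5) run through all affine pairs, each exactly once. Consequently, on the annuli in question,
$$\sup|V_a-V_{a'}|\asymp|a-a'|_R. \tag{5.6}$$

**Proposition 5.3.** *There is a model which, outside a compact set, is the graph over $L$ of $dV$, with $V=O(|X|^{-1/2})$.*

*Proof.* For large dyadic $R$, define
$$E(R)=\min_{|a|_R\leqslant\delta|b|R}\ \sup_{R\leqslant|X|\leqslant4R}|V_a|.$$
By Lemma 5.2, $E(R)=o(|b|R)=O(R^{5/4})$. By (5.6), minimisers satisfy $|a|_R=o(|b|R)$.

Suppose $R^{1/2}E(R)$ is unbounded. Choose $R_i$ to maximise $R^{1/2}E(R)/\max\{1,(R/i)^2\}$. Then $R_i\to\infty$, and for each fixed $j\in\mathbb Z$ and large $i$,
$$E(2^jR_i)\leqslant\max\{2^{3j/2},2^{-j/2}\}\,E(R_i).$$
Let $V_{i,j}$ belong to a minimiser at scale $2^jR_i$. Consecutive annuli overlap. So by (5.4)–(5.6), the functions $(V_{i,j}-V_{i,0})/E(R_i)$ are bounded on each fixed annulus at scale $R_i$, and they converge to affine pairs.

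By Lemma 4.1, $V_{i,0}/E(R_i)$ converges to a harmonic pair on $P_\pm\setminus\{0\}$. On the $j$-th annulus this pair lies within $\max\{2^{3j/2},2^{-j/2}\}$ of an affine pair. Expand it in spherical harmonics. The bound for $j\to\infty$ excludes degrees at least $2$. The bound for $j\to-\infty$ excludes degrees at most $2-n\leqslant-1$. So the limit is affine.

By (5.5), we can cancel this limit with a change of parameter of size $O(E(R_i))$. By Lemma 4.1, the new model has $\sup|V|=o(E(R_i))$ on $R_i\leqslant|X|\leqslant4R_i$. This contradicts minimality. Hence $E(R)\leqslant CR^{-1/2}$.

Join the minimisers at scales $R'$ and $2R'$ by a segment in parameter space. Along it, $|f|\leqslant C(R')^{-1/2}$ on all of $B_{4R'}$. Concatenate these segments over dyadic $R'\geqslant R$. By (5.4) and (5.6), the resulting path has length at most $CR^{-1/2}$ for $|\cdot|_R$. So it stays in the admissible range and converges to a model. This model is independent of $R$ and satisfies the required bound. ∎

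After a dilation and a translation, we may assume that this model is $\mathcal J=\mathcal J_w$. Elliptic estimates show that $\nabla V$ and $\nabla^2V$ also tend to zero at infinity.

### 5.4 Partial compactification

Let $\chi$ be a cut-off at scale $R$, equal to $0$ on $B_{2R}$ and to $1$ outside $B_{3R}$. Replace $L$ outside $B_{2R}$ by the graph of $d(\chi V)$. For large $R$ this gives a connected, embedded, exact Lagrangian $L_R$. It equals $L$ in $B_R$ and $\mathcal J$ outside $B_{3R+1}$. Its Lagrangian angle is small, so it is graded.

At a point of $L_R\cap\mathcal J$ outside $B_R$, the two potentials differ by $2(1-\chi)V$. Therefore
$$|\beta_{L_R}-\beta_{\mathcal J}|\leqslant CR^{-1/2}\qquad\text{on }(L_R\cap\mathcal J)\setminus B_R. \tag{5.7}$$

Next we straighten $\mathcal J$. For $y=\gamma s$, define linear symplectic maps $M_y$ of $\mathbb C^m$ by
$$M_y(\xi+i\eta)_j=w_j(s)\xi_j+i\eta_j/\bar w_j(s).$$
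Put $Q_y(\zeta)=\frac12\omega(M_y\zeta,\partial_yM_y\zeta)$ and $\varphi(y)=\frac12|w_1(s)|^2$. In the coordinates
$$\zeta=\xi+i\eta=M_y^{-1}z,\qquad\tilde x=x+Q_y(\zeta)-\varphi(y),$$
we have $\omega=\sum d\xi_j\wedge d\eta_j+d\tilde x\wedge dy$. Since $Q_y(\xi)=\frac12|\xi|^2$, the model is $\{\eta=0,\ \tilde x=0\}$.

If $T<\infty$, these coordinates cover only a slab. Near its boundary, $\varphi(y)-Q_y(\xi)>4R$ whenever $|M_y\xi|\leqslant4R$. Modify $M_y$ there and extend it smoothly to all $y\in\mathbb R$, choosing $\varphi$ large enough to retain this inequality.

In either case we obtain a symplectomorphism $\mathbb C^n\cong T^*\mathbb R^n\subset T^*S^n$, under which the zero section $\bar{\mathcal J}$ agrees with $\mathcal J$ in $B_{4R}$. Define
$$\bar L_R=(L_R\cap B_{4R})\cup(\bar{\mathcal J}\setminus B_{4R}).$$
This is a closed, connected, embedded, exact, graded Lagrangian in $T^*S^n$. Since $\mathbb C^n$ is contractible, the identification preserves degrees of intersection points. It also preserves differences of potentials at those points, apart from the factor $2$ in $d\lambda=2\omega$.

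**Lemma 5.4.** *The objects $\bar L_R$ and $\bar{\mathcal J}$ are isomorphic.*

*Proof.* By Theorem 2.3 they agree up to a shift. They meet the cotangent fibre at infinity in the same single point, with the same degree. So the shift is zero. ∎

### 5.5 Small holomorphic strip argument

*Proof of Theorem 1.3.* It remains to show $L=\mathcal J$. Suppose there is a point $p_0\in\mathcal J\setminus L$. Fix a ball $D$ centred at $p_0$ whose closure misses $L$, and take $R$ large.

We perturb $\bar L_R$ in two steps. First apply a small generic translation near $B_R$, cut off by a Hamiltonian. By Sard's theorem the result is transverse to $\mathcal J$ near $B_R$, and it is still special Lagrangian there. Then make a much smaller Hamiltonian perturbation away from $B_R$, to achieve transversality everywhere.

All intersection points in $B_R$ now have degrees between $1$ and $n-1$. All other intersection points are as close as we wish to $(\bar L_R\cap\bar{\mathcal J})\setminus B_R$. By (5.7), the potentials differ by at most $CR^{-1/2}$ at every intersection point of degree $0$ or $n$.

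Choose an almost complex structure which is standard on $D$. Lemma 5.4 and Proposition 2.4 give a holomorphic strip $\Sigma$ through $p_0$ with
$$\operatorname{Area}(\Sigma)\leqslant CR^{-1/2}.$$
Inside $D$, the boundary of $\Sigma$ lies only on the fixed smooth Lagrangian $\mathcal J$. The monotonicity lemma for holomorphic curves with Lagrangian boundary [Si] gives
$$\operatorname{Area}(\Sigma\cap D)\geqslant c>0,$$
with $c$ independent of $R$. For large $R$ these bounds contradict each other.

Hence $\mathcal J\subset L$. Both are connected and properly embedded, so $L=\mathcal J$. ∎

Two questions remain.

- Can the power rate be dropped for $k\geqslant2$? It was used only in Proposition 4.6. One would need the balancing formula (4.4) when the neck degenerates in some directions of the axis.
- For $k=1$ we assumed convergence to $\mathbf C$ along all scales. Does convergence along a single sequence of scales suffice?
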